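\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathscr H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\by}{\bar y}
\newcommand{\bL}{\mathbf L}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}

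\begin{document}

\title{Ruelle and Selberg zeta functions on manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ruelle zeta function and the Poincar\'e series of a geometrically finite manifold of pinched negative curvature extend meromorphically to the complex plane, provided the metric is locally symmetric in the cusps. The cusps may have any rank and holonomy, and the metric is merely smooth elsewhere. In particular, the Selberg zeta function of every non-elementary geometrically finite locally symmetric manifold of rank one is meromorphic. We first expand the transfer operator of a model cusp into a meromorphic operator of finite rank and a summable remainder. We then prove a gluing formula which joins the model cusps to the compact core in a single Fredholm determinant. The continuation follows by combining the two steps.
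\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The zeta functions of Selberg \cite{Sel} and Ruelle \cite{Rue} are Euler products over the closed geodesics of a negatively curved manifold. They converge in a half plane only. Their relations to the spectrum, to topology and to analytic torsion, surveyed in \cite{Spi}, concern points outside that half plane. Meromorphic continuation is therefore the first problem of the subject. Smale \cite{Sma} raised it for general hyperbolic flows.

The problem is solved when the closed geodesics stay in a compact set. Real analytic methods go back to Ruelle \cite{Rue} and Fried \cite{Fri}, and Patterson and Perry \cite{PP} studied the divisor for convex cocompact hyperbolic manifolds. Smooth Anosov flows were treated by Giulietti, Liverani and Pollicott \cite{GLP} and by Dyatlov and Zworski \cite{DZ}. Open systems are due to Dyatlov and Guillarmou \cite{DG}, and smooth pseudo-Anosov flows to J\'ez\'equel and Zung \cite{JZ}. Dang and Rivi\`ere \cite{DR} continued the Poincar\'e series of closed manifolds.

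In the presence of cusps, the known results on zeta functions require a locally symmetric metric. The trace formula applies in finite volume, see Gangolli and Warner \cite{GW} and Gon and Park \cite{GP}. Geometrically finite hyperbolic surfaces were treated by Guillop\'e \cite{Gui} and by Borthwick, Judge and Perry \cite{BJP}. For surfaces there is also a transfer operator method, which was introduced by Mayer \cite{May} and extended to non-unitary twists by Fedosova and Pohl \cite{FP}.

To our knowledge two cases have remained open. The first is variable curvature, even for surfaces of finite area. Here Guedes Bonthonneau and Weich \cite{GBW} continued the resolvent of the geodesic vector field when the cusps are real hyperbolic of maximal rank. The second case is that of general geometrically finite groups in dimension at least three, where cusps of lower rank and screw motions occur. Here Guillarmou and Mazzeo \cite{GM} continued the resolvent of the Laplacian and the Poincar\'e series of real hyperbolic manifolds. Neither work continues the zeta function. We settle both cases, and we allow complex, quaternionic and octonionic cusps as well.

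The division into a compact core and model cusps is as in Vertman's Cheeger--M\"uller theorem on manifolds with cusps \cite{Ver}. He evaluates a regularized determinant on a model cusp, where a divergent double sum is continued by removing finitely many terms of an asymptotic expansion. A gluing formula then attaches the cusp to an arbitrary compact core. Our proof has a similar outline, with the geodesic flow in place of the Hodge Laplacian. Our double sum runs over the parabolic group and over frequencies. The removed terms form an operator of finite rank, which carries all the poles and depends on the cusp alone. No theorem of \cite{Ver} is used.

The paper proceeds as follows. The results are stated in \S\ref{pre}. In \S\ref{sums} we continue certain sums over parabolic groups, and in \S\ref{model} we apply this to the model cusp. In \S\ref{cut} we cut the flow into a core part and cusp parts. The gluing formula is proved in \S\ref{gluing}, and the main results are deduced in \S\ref{final}.

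\begin{remark}
Several other ideas are borrowed. The splitting of a transfer operator into a triangular part and a trace class part is due to Baladi and Tsujii \cite{BT}, and our use of Fourier series follows Faure and Roy \cite{FR}. Taylor expansion at a parabolic point is Mayer's device \cite{May}. The parametrization of a hyperbolic map by one incoming and one outgoing coordinate is used by Rugh \cite{Rug}, and the description of hyperbolicity by quadratic forms by Lewowicz \cite{Lew}. Poincar\'e series are written as intersections of currents in \cite{DR}.
\end{remark}

\begin{remark}
We do not identify the zeros with resonances, and we prove no growth estimates.
\end{remark}

\section{Preliminaries and statement of the main results}\label{pre}

\subsection{Manifolds with standard cusps}

Let $\HH$ be a negatively curved symmetric space with maximal sectional curvature $-\kappa^2$, and let $G$ be its isometry group. Fix transvections $a_t$ along a unit speed geodesic $a_to$ from $0$ to $\infty\in\partial\HH$. Let $K_0$ be the pointwise stabilizer of this geodesic, and let $w\in G$ fix $o$ and reverse the geodesic. Then $S\HH=G/K_0$, and the geodesic flow is right multiplication by $a_t$.

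Let $N$ and $\bar N$ be the horospherical subgroups fixing $\infty$ and $0$. The Lie algebra of $N$ is $\fn_1\oplus\fn_2$, and $\operatorname{Ad}(a_t)=e^{j\kappa t}$ on $\fn_j$. Put $d_N=\dim\fn_1+2\dim\fn_2$. We identify $N$ with $\partial\HH\setminus\{\infty\}$ by $x\mapsto x\cdot0$. The height $b(xa_to)=t$ is concave along geodesics. A \emph{standard cusp} is a quotient
\[
U=\Gamma\backslash\{b\ge-2\},
\]
where $\Gamma\subset NK_0$ is infinite, discrete and torsion free.

\begin{defn}\label{def-M}
Let $M$ be a complete connected non-elementary manifold of dimension $d+1$, with curvature between two negative constants. We say that $M$ is \emph{geometrically finite with standard cusps} if it contains finitely many disjoint standard cusps such that, for every $T$, the complement of the sets $\{b>T\}$ in the convex core is compact.
\end{defn}

Different cusps may be modelled on different spaces $\HH$. Every pinched negatively curved manifold of finite volume whose ends are standard cusps belongs to this class. So does every non-elementary geometrically finite quotient of $\HH$ by a torsion free group, see \cite{Bow,Rob}.

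\subsection{Dynamical determinants}

Let $\varphi_t$ be the geodesic flow on $SM$. Let $V\to SM$ be a smooth complex vector bundle with a smooth linear lift $\cT_t$ of $\varphi_t$. We call $V$ \emph{standard} if over each cusp it is a direct sum of bundles of the form
\begin{equation}\label{bundle}
[g,v]=[\gamma gk,(\rho(\gamma)\otimes\sigma(k)^{-1})v],\qquad \cT_t[g,v]=[ga_t,e^{\lambda t}v].
\end{equation}
Here $\lambda\in\C$, and $\rho$ and $\sigma$ are finite dimensional representations of $\Gamma$ and $K_0$. We require that all eigenvalues of all $\rho(\gamma)$ have modulus one.

A flat bundle $E\to M$ pulls back to a standard bundle if its cusp holonomy has this property. We then say that $E$ has \emph{non-expanding cusp monodromy}, as in \cite{FP}. Unitary bundles are examples.

For an oriented closed geodesic $c$ we write $\ell_c$ for its length, $m_c$ for its multiplicity, $P_c$ for its linearized Poincar\'e map and $\cT_c$ for the holonomy of $V$. Put
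\begin{equation}\label{det}
\cD(s,V)=\exp\Big(-\sum_c\frac{e^{-s\ell_c}\tr\cT_c}{m_c\,|\det(1-P_c)|}\Big).
\end{equation}
This series and those below converge absolutely for large $\Re s$, by Lemma \ref{conv}.

\subsection{Continuation of determinants and zeta functions}

From now on $M$ is as in Definition \ref{def-M}.

\begin{thm}\label{main}
For every standard bundle $V$, the function $\cD(s,V)$ extends meromorphically to $\C$. Its poles lie in the finitely many progressions $\lambda+\frac\kappa2\Z$ given by the cusps and by the summands \eqref{bundle}. The order of each pole is bounded by a number which depends only on its position, on the cusps and on the restriction of $V$ to the cusps.
\end{thm}

\begin{cor}\label{zeta}
Let $E$ be a flat bundle with non-expanding cusp monodromy, and let $\rho(c)$ denote its holonomy along $c$.
\begin{enumerate}
\item The Ruelle zeta function
\[
\zeta(s)=\prod_{c\ \mathrm{primitive}}\det\big(1-e^{-s\ell_c}\rho(c)\big)
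\]
extends meromorphically to $\C$.
\item Suppose that $M$ is a quotient of $\HH$. Let $\sigma(c)$ be the holonomy of the homogeneous bundle defined by a representation $\sigma$ of $K_0$, and let $P_c^s$ be the stable part of $P_c$. Then the Selberg zeta function
\[
Z(s)=\prod_{c\ \mathrm{primitive}}\ \prod_{k\ge0}\det\big(1-e^{-s\ell_c}\rho(c)\otimes\sigma(c)\otimes\operatorname{Sym}^kP_c^s\big)
\]
extends meromorphically to $\C$.
\end{enumerate}
\end{cor}

\subsection{Continuation of Poincar\'e series}

\begin{thm}\label{poincare}
Let $E$ be as above and let $q,q'\in M$. The series
\[
\mathcal P(s)=\sum_ce^{-s\ell_c}\rho(c)\in\operatorname{Hom}(E_q,E_{q'}),
\]
taken over the geodesic arcs $c$ from $q$ to $q'$, extends meromorphically to $\C$. If $M$ is a quotient of $\HH$ with $\kappa=1$ and $q\ne q'$, then so does the value at $(q,q')$ of the kernel of the scalar resolvent $(\Delta-s(d_N-s))^{-1}$.
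\end{thm}

\section{Homogeneous functions and sums over parabolic groups}\label{sums}

\subsection{The Bruhat decomposition}

Every $h\in NK_0\setminus K_0$ lies in the open Bruhat cell. So it has a unique decomposition
\begin{equation}\label{bruhat}
h=\by(h)\,a_{t(h)}\,m(h)\,w^{-1}\,\by'(h)^{-1},\qquad \by(h),\by'(h)\in\bar N,\quad m(h)\in K_0,
\end{equation}
with factors smooth in $h$. For $n\in N$ and $k\in K_0$, uniqueness gives
\[
\by(nk)=\by(n),\quad t(nk)=t(n),\quad \by'(nk)=k^{-1}\by'(n)k,\quad m(nk)=m(n)w^{-1}kw.
\]
Conjugating $n$ by $a_u$ conjugates $\by(n)$ and $\by'(n)$ by $a_u$, leaves $m(n)$ unchanged, and adds $2u$ to $t(n)$. The map $n\mapsto\by'(n)$ is a diffeomorphism of $N\setminus\{1\}$ onto $\bar N\setminus\{1\}$, since $\by'(n)\cdot\infty=n^{-1}\cdot0$. Let $j(nk)$ be its Jacobian at $n$ with respect to Haar measures.

We say that a function $f$ on $N\setminus\{1\}$ has degree $z$ if $f(a_una_{-u})=e^{z\kappa u}f(n)$. Let $\cH^z$ be the span of the functions $nk\mapsto f(n)\phi(k)$, where $f$ is smooth of degree $z$ and $\phi$ is a matrix coefficient of a finite dimensional representation of $K_0$. The formulas above show the following.
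\begin{itemize}
\item The function $|h|:=e^{\kappa t(h)/2}$ belongs to $\cH^1$. It is a homogeneous norm on $N$.
\item The graded coordinates of $\log\by(h)$ and $\log\by'(h)$ belong to $\cH^{-1}$ or $\cH^{-2}$.
\item The entries of $\sigma(m(h))^{-1}$ belong to $\cH^0$, and $j\in\cH^{-2d_N}$.
\end{itemize}

\begin{lemma}\label{taylor}
Let $f\in\cH^0$, let $x,x'$ range over a compact subset of $N$, and let $z$ range over a bounded subset of $\C$. As $|h|\to\infty$, the function $f(x^{-1}hx')|x^{-1}hx'|^{-z}$ and its derivatives in $x,x'$ are $O(|h|^{-\Re z})$. For every $A$ this function equals a finite sum
\[
\sum_i\pi_i(x)\,\pi_i'(x')\,\pi_i''(z)\,f_i(h)\,|h|^{-z-j_i}
\]
up to an error $O(|h|^{-\Re z-A})$. Here $\pi_i,\pi'_i,\pi''_i$ are polynomials, $f_i\in\cH^0$, and the $j_i\ge0$ are integers.
\end{lemma}

\begin{proof}
Differentiation by an element $Y\in\fn_j$, on either side, maps $\cH^z$ to $\cH^{z-j}$. For the right side this follows from $nk\exp(Y)=n\exp(\operatorname{Ad}(k)Y)k$. Moreover $Y|h|^{-z}=-z|h|^{-z}\,Y\log|h|$, and $Y\log|h|\in\cH^{-j}$. Now apply Taylor's formula along the path $\exp(-u\log x)\,h\exp(u\log x')$, $0\le u\le1$. On this path the norm is comparable to $|h|$.
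\end{proof}

\subsection{Continuation of the sums}

Let $\Gamma$ and $\rho$ be as in \eqref{bundle}. By discreteness,
\begin{equation}\label{count}
\#\{\gamma\in\Gamma:|\gamma|\le T\}=O(T^{d_N}).
\end{equation}

\begin{prop}\label{lattice}
The matrices $\rho(\gamma)^{\pm1}$ grow at most polynomially in $|\gamma|$. Let $\phi$ be an entry of $\rho(\gamma)^{-1}$, let $f\in\cH^0$ and let $R>0$. Then
\[
\sum_{|\gamma|\ge R}\phi(\gamma)f(\gamma)|\gamma|^{-z}
\]
extends meromorphically to $\C$. Its poles are simple and lie in $\Z$.
\end{prop}

\begin{proof}
We use the Auslander--Bieberbach theorem in the form proved in \cite{AX}. After conjugation by an element of $N$, a finite index subgroup $\Gamma_0\subset\Gamma$ preserves a connected subgroup $N_0\subset N$ and acts on it freely and cocompactly by left translations. The conjugation only moves $o$ on its horosphere, and we choose $o$ accordingly. Thus $\gamma=n_\gamma k_\gamma$ for $\gamma\in\Gamma_0$, where $\gamma\mapsto n_\gamma$ is an isomorphism onto a lattice in $N_0$ and $\gamma\mapsto k_\gamma$ is a homomorphism.

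The group $\Gamma_0$ is nilpotent. After passing to finite index, the $k_\gamma$ lie in a torus and $\rho(\Gamma_0)$ has connected Zariski closure. Then $\rho|_{\Gamma_0}$ is a direct sum of unipotent representations twisted by unitary characters. By Malcev's theorem, unipotent representations are polynomial in $\log n_\gamma$. This proves the growth statement.

Since $N_0$ has step at most two, there is a finite index subgroup $\Gamma_1\subset\Gamma_0$ with two properties. The set $\mathcal L=\{\log n_\gamma:\gamma\in\Gamma_1\}$ is an additive lattice in the Lie algebra $\fn_0$ of $N_0$, and $\exp(\frac12[Y,Y'])$ lies in the commutator subgroup of $\Gamma_0$ for $Y,Y'\in\mathcal L$. Every unitary character of $\Gamma_0$ is then of the form $e^{i\theta(Y)}$ on $\mathcal L$, with $\theta$ linear.

Lemma \ref{taylor} reduces the sum over a coset $\Gamma_1\gamma_0$ to finitely many sums over $\Gamma_1$, up to a function holomorphic in a half plane as large as we please. It therefore suffices to treat
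\[
\sum_{Y\in\mathcal L\setminus0}e^{i\theta(Y)}\pi(Y)f(\exp Y)|\exp Y|^{-z},
\]
where $\pi$ is a polynomial and $f$ has degree zero on $N$.

Let $\mathfrak v$ be the projection of $\fn_0$ to $\fn_1$, and put $\mathfrak z=\fn_0\cap\fn_2$. Then $Y=v+\zeta+l(v)$ with $(v,\zeta)\in\mathfrak v\oplus\mathfrak z$ and a linear map $l:\mathfrak v\to\fn_2$. Expand in powers of $l(v)$. A factor $l(v)$ has degree one and the accompanying derivative lowers the degree by two, so the expansion is asymptotic. We are left with sums
\[
\sum_{Y\in\mathcal L}e^{i\theta(Y)}u_z(Y),
\]
where $u_z$ is smooth and entire in $z$. Outside a compact set, $u_z$ is homogeneous in $(v,\zeta)$ with weights $(1,2)$, of degree $j-z$ for some $j\in\Z$.

Apply the Poisson formula. Each derivative lowers the degree of $u_z$. Integration by parts therefore shows that $\hat u_z(\xi)$ is entire in $z$ for $\xi\neq0$, and rapidly decreasing in $\xi$. At most one term has $\xi=0$, and that term is $\int u_z$. In polar coordinates it has at most one pole, which is simple and lies at $z=j+\dim\mathfrak v+2\dim\mathfrak z$.
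\end{proof}

\section{The transfer operator of a model cusp}\label{model}

Fix a cusp $U$ and a summand \eqref{bundle} of $V$. Let $O\subset\bar N$ be a small neighbourhood of $1$, invariant under conjugation by $K_0$. The hypersurfaces
\[
\Sigma^-=\Gamma\backslash\{x\by K_0\},\qquad \Sigma^+=\Gamma\backslash\{x\by wK_0\},\qquad (x,\by)\in N\times O,
\]
are transverse to the flow and lie over $\{|b|<1\}$. The height increases along the flow at $\Sigma^-$ and decreases at $\Sigma^+$. The coordinate $x$ is the backward endpoint of the geodesic on $\Sigma^-$, and the forward endpoint on $\Sigma^+$. A geodesic of $\HH$ meets the lift of each hypersurface at most once. We use the group elements $x\by$ and $x\by w$ to trivialize $V$ over these lifts.

Fix $\vartheta\in C_c^\infty(N)$ with $\vartheta\ge0$ and $\sum_\gamma\vartheta(\gamma\cdot x)\le1$. Let $x,x'\in\supp\vartheta$, let $|\gamma|\ge R$ with $R$ large, and put $h=x^{-1}\gamma x'$. Then \eqref{bruhat} reads
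\[
x\,\by(h)\,a_{t(h)}\,m(h)=\gamma\,x'\,\by'(h)\,w.
\]
So the flow carries the point
\[
p_\gamma(x,x')=(x,\by(h))\in\Sigma^-\qquad\text{to}\qquad p'_\gamma(x,x')=(x',\by'(h))\in\Sigma^+
\]
in time $t(h)$. We call this orbit segment an \emph{excursion}. Put $p_\infty(x,x')=(x,1)$ and $p'_\infty(x,x')=(x',1)$. By Lemma \ref{taylor},
\begin{equation}\label{limit}
p_\gamma=p_\infty+O(|\gamma|^{-1}),\qquad p'_\gamma=p'_\infty+O(|\gamma|^{-1}),
\end{equation}
with all derivatives.

Let $L_\gamma(s)$ be the operator which transports a section of $V$ along these excursions by $e^{-st}\cT_t$, with weight $\vartheta(x)\vartheta(x')$. We pair with a section $g\,dx'd\by'$ of the dual bundle and change variables from $\by'$ to $x$. This gives
\begin{multline}\label{kernel}
\langle L_\gamma(s)f,g\rangle=\iint\vartheta(x)\vartheta(x')\,j(h)\,|h|^{2(\lambda-s)/\kappa}\\
\times\big\langle(\rho(\gamma)\otimes\sigma(m(h)))^{-1}f(x,\by(h)),\ g(x',\by'(h))\big\rangle\,dx\,dx'.
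\end{multline}

A \emph{cusp functional} on $\Sigma^\pm$ is a distribution of the form
\[
f\mapsto\int\vartheta(x)\pi(x)(\partial_{\by}^\alpha f_i)(x,1)\,dx,
\]
where $\pi$ is a polynomial and $f_i$ is a component of $f$.

\begin{thm}\label{cusp}
Let $\Omega\subset\C$ be a disc. There is $A_0\ge0$ such that the following holds uniformly for $s\in\Omega$.
\begin{enumerate}
\item The amplitude in \eqref{kernel}, each of its derivatives, and $\|L_\gamma(s)\|_{L^2}$ are $O(|\gamma|^{A_0})$.
\item For every $A$ there are an integer $A'$, finitely many cusp functionals $l_i$ on $\Sigma^-$ and $l_i'$ on $\Sigma^+$, and entire functions $c_i(\gamma,s)=O(|\gamma|^{A_0})$ such that
\[
\Big|\langle L_\gamma(s)f,g\rangle-\sum_ic_i(\gamma,s)\,l_i(f)\,l'_i(g)\Big|\le C|\gamma|^{-A}\|f\|_{C^{A'}}\|g\|_{C^{A'}}.
\]
The number of terms depends only on $A$, $\Omega$, the cusp and \eqref{bundle}.
\item The series $c_i(s)=\sum_{|\gamma|\ge R}c_i(\gamma,s)$ converge absolutely in a half plane independent of $A$ and $\Omega$. They extend meromorphically to $\C$, with at most simple poles, all in $\lambda+\frac\kappa2\Z$.
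\end{enumerate}
\end{thm}

\begin{proof}
The amplitude bounds follow from Lemma \ref{taylor} and the polynomial growth of $\rho$. The $L^2$ bound follows as well, since the flow preserves the Liouville measure on transversals, and $p_\gamma$ and $p'_\gamma$ have bounded multiplicity.

Expand $f$ in $\log\by$ and $g$ in $\log\by'$ at the origin, to an order $A'\ge A+A_0$. Both variables are $O(|\gamma|^{-1})$, so the error is as claimed. Each term of the expansion is the integral of
\[
\vartheta(x)\vartheta(x')\;\partial^\alpha f_i(x,1)\;\partial^{\alpha'}g_{i'}(x',1)\;\phi(\gamma)\;\tilde f(h)\,|h|^{2(\lambda-s)/\kappa-j}.
\]
Here $\phi$ is an entry of $\rho(\gamma)^{-1}$, $\tilde f\in\cH^0$, and $j\ge0$ is an integer. Apply Lemma \ref{taylor} to the last two factors. This separates the variables $x$, $x'$ and $\gamma$, and proves (2). Statement (3) follows from \eqref{count} and Proposition \ref{lattice}.
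\end{proof}

\section{Cutting the geodesic flow along the cusps}\label{cut}

\subsection{A cross section}

Fix $q,q'\in M$, and shrink the cusps so that they do not contain these points. We call a geodesic \emph{relevant} if it is closed or is an arc from $q$ to $q'$. By convexity, relevant geodesics stay in a fixed closed neighbourhood of the convex core, of bounded radius. Let $\cK\subset SM$ be the set of unit vectors based in that neighbourhood and outside the interiors of the cusps. It is compact.

Consider a passage of a relevant geodesic through a cusp, lifted and extended to a geodesic of $\HH$. Its entry and exit vectors lie in $\cK$. The backward endpoint of an entering vector is different from $\infty$ and depends continuously on the vector. The same holds for the forward endpoint of an exiting vector. So both endpoints lie in $\Gamma\cdot B$, for a fixed compact set $B\subset N$. We choose $\vartheta$ so that $\sum_\gamma\vartheta(\gamma\cdot x)=1$ on $\Gamma\cdot B$.

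Next we choose a hypersurface $\Sigma\subset SM$ and a function $\chi\in C_c^\infty(\Sigma,[0,1])$ with the following properties.
\begin{enumerate}
\item[(S1)] $\Sigma$ is relatively compact in an embedded hypersurface transverse to the flow. Its closure is disjoint from $S_qM\cup S_{q'}M$.
\item[(S2)] The orbit of each point of $\cK$ meets $\{\chi=1\}$ at a time in $(0,1)$ and at a time in $(-1,0)$.
\item[(S3)] Over $\{b>-1\}$, the set $\Sigma$ is an open subset of $\Sigma^-\cup\Sigma^+$. There $\chi=1$ near the points $(x,1)$ with $x\in\Gamma\cdot\supp\vartheta$.
\end{enumerate}
For (S2), cover $\varphi_{\pm1/2}\cK$ by the short flow boxes of finitely many small transverse discs. These discs lie away from $\{b\ge-1\}$. They are made disjoint one after another, as in \cite{BW}. Each point of a new disc has a neighbourhood which, after a small shift along the flow, avoids the earlier discs and $S_qM\cup S_{q'}M$. Finitely many such neighbourhoods suffice, and we shift them by distinct times.

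A \emph{segment} is a pair $(z,t)$ with $t>0$, $z\in\Sigma$ and $\varphi_tz\in\Sigma$. Segments form a manifold, and $t$ is bounded below on it by (S1). Extend $\chi$ by zero to $SM$, and define the smooth weight
\begin{equation}\label{omega}
\omega(z,t)=\chi(\varphi_tz)\prod_{0<t'<t}\big(1-\chi(\varphi_{t'}z)\big).
\end{equation}
Imagine an orbit which stops at each crossing $z'$ of $\Sigma$ independently with probability $\chi(z')$. Then $\omega(z,t)$ is the probability that the first stop after $z$ occurs at time $t$.

For $R$ large, the excursions with $|\gamma|\ge R$ are segments with $\omega=1$. Indeed they stay in $\{b>-1\}$ by concavity, and so have no intermediate crossing. Given a segment, let $\theta$ be the sum of $\vartheta(x)\vartheta(x')$ over all the ways of writing it as an excursion with $|\gamma|\ge R$. The function $\theta$ is smooth and $0\le\theta\le\omega$.

\begin{lemma}\label{long}
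There is $T$ such that every segment of a relevant geodesic with $\omega\ne0$ and $t>T$ is an excursion with $\theta=1$.
\end{lemma}

\begin{proof}
The interior of the segment does not meet $\{\chi=1\}$. By (S2), it avoids $\cK$ except within time one of its ends. So its middle part belongs to a single long passage through a cusp, with endpoints $x_1,x_2\in\Gamma\cdot B$. A long passage has $|x_1^{-1}x_2|$ large. It therefore crosses $\Sigma^-$ and $\Sigma^+$ at points where $\chi=1$, within bounded time of its entry and exit. It has no crossing in between. So the segment is the piece between these two crossings. Every way of writing this piece as an excursion has $|\gamma|\asymp|x_1^{-1}x_2|$, which exceeds $R$ if $T$ is large. Hence
\[
\theta=\sum_\gamma\vartheta(\gamma\cdot x_1)\sum_\gamma\vartheta(\gamma\cdot x_2)=1.\qedhere
\]
\end{proof}

\begin{lemma}\label{conv}
The series and products of \S\ref{pre} converge absolutely for large $\Re s$.
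\end{lemma}

\begin{proof}
No closed geodesic lies in a cusp, so every relevant geodesic meets $\cK$. The universal cover has at most exponential volume growth. Hence the number of relevant geodesics of length at most $\ell$ is $O(e^{C\ell})$. The eigenvalues of $P_c$ stay away from the unit circle, so $|\det(1-P_c)|$ is bounded below. Finally, cut $c$ at the points where $\chi=1$. By Lemma \ref{long}, each piece has bounded length or is an excursion. Since $\rho$ grows polynomially on the cusp groups, we get $\|\cT_c\|\le Ce^{C\ell_c}$.
\end{proof}

\subsection{The transfer operator}

Fix $\tilde\chi\in C_c^\infty(\Sigma,[0,1])$ equal to one on $\supp\chi$. Fix a cutoff $\theta_0(t)\in[0,1]$, equal to one for $t\le T$ and to zero for $t\geq T+1$. Let $L_{\rm core}(s)$ transport sections by $e^{-st}\cT_t$ along all segments, with the compactly supported weight $\tilde\chi(z)\theta_0(t)(\omega-\theta)$. Put
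\begin{equation}\label{L}
L(s)=L_{\rm core}(s)+\sum_{\rm cusps}\ \sum_{|\gamma|\ge R}L_\gamma(s),
\end{equation}
where $L_\gamma$ now includes all summands of $V$. By Lemma \ref{long}, a segment of a relevant geodesic which starts in $\supp\chi$ has total weight $\omega$ in \eqref{L}. Every segment of non-zero weight ends in $\supp\chi$.

\subsection{Hyperbolicity}

The symplectic form identifies $T_z^*\Sigma$ with the space of normal Jacobi fields $J$ along the geodesic through $z$. This identification commutes with the Poincar\'e maps. Put $Q=\langle J,J'\rangle$. The Jacobi equation and the curvature bound give
\[
\frac{d}{dt}Q\ge c\,(|J|^2+|J'|^2).
\]
We integrate this inequality, and bound the right side from below on a short interval at each end. It follows that, if a segment carries the covector $\xi$ to $\eta$, then
\begin{equation}\label{hyp}
Q(\eta)-Q(\xi)\ge c_0(|\xi|^2+|\eta|^2),
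\end{equation}
with $c_0>0$ independent of the segment.

For an excursion the relation between $\xi$ and $\eta$ is $p_\gamma^*\xi=p_\gamma'^*\eta$. Since $(p_\infty,p'_\infty)$ is an immersion, \eqref{limit} allows us to pass to the limit in \eqref{hyp}. We obtain
\begin{equation}\label{hyp2}
Q(\xi)\le-c_0|\xi|^2\ \text{ if }p_\infty^*\xi=0,\qquad Q(\eta)\ge c_0|\eta|^2\ \text{ if }p_\infty'^*\eta=0.
\end{equation}

\section{Gluing formula for the dynamical determinant}\label{gluing}

\subsection{A weighted Fourier space}

Cover $\supp\tilde\chi$ by finitely many charts, each identified with a small ball in the torus $(\R/2\pi\Z)^{2d}$, and trivialize $V$ over them. Choose real cutoffs $\psi_a$ in the charts with $\sum\psi_a^2=1$ on $\supp\tilde\chi$. Put $If=(\psi_af)_a$ and $I^*(f_a)_a=\sum\psi_af_a$.

We take the charts so small that \eqref{hyp} and \eqref{hyp2} remain true, with a constant $c_1>0$, when $Q$ and the norm are replaced in chart $a$ by a constant form $Q_a$ and the Euclidean norm. These choices do not depend on $R$, which we may still enlarge.

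For a frequency $\xi\in\Z^{2d}$ in chart $a$ define
\[
F(\xi)=Q_a(\xi)+\tfrac{c_1}4\sgn(Q_a(\xi))|\xi|^2,\qquad \mathcal G(\xi)=\sgn(F(\xi))\log(1+|F(\xi)|),
\]
where $\sgn0=1$. Choose $C_1$ with $|F(\xi)|\le C_1|\xi|^2$, and put $\varepsilon=c_1/(2+2C_1)$. The \emph{level} of $\xi$ is the integer $\nu=\lfloor\mathcal G(\xi)/\varepsilon\rfloor$. Each level contains finitely many frequencies, and
\begin{equation}\label{level}
\nu\ge0\iff Q_a(\xi)\ge0,\qquad 1+|\xi|\asymp e^{\varepsilon|\nu|/2}.
\end{equation}
Let $\Pi_\nu$ be the orthogonal projection onto the Fourier modes of level $\nu$. For $\beta>0$, let $\fh$ be the Hilbert space with norm
\[
\|u\|^2=\sum_{\nu\in\Z}e^{-2\beta\nu}\|\Pi_\nu u\|_{L^2}^2.
\]

Write $\bL_{\rm core}=IL_{\rm core}I^*$ and $\bL_\gamma=IL_\gamma I^*$. We consider the matrix entry of such an operator from a frequency $\xi$ of level $\nu$ in chart $a$ to a frequency $\eta$ of level $\mu$ in chart $a'$. We put
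\[
r=\max(|\mu|,|\nu|),\qquad \Lambda=e^{\varepsilon r/2}\asymp1+|\xi|+|\eta|.
\]
In orthonormal bases of $\fh$ the entry is multiplied by $e^{-\beta(\mu-\nu)}$, which is at most $\Lambda^{4\beta/\varepsilon}$. The trace norm is at most the sum of the absolute values of these weighted entries.

We call an operator \emph{triangular} if its entries vanish for $\mu\le\nu$. Let $S$ be bounded on $L^2$. Keep any collection of its blocks $\Pi_\mu S\Pi_\nu$ with $\mu-\nu\ge k\geq 1$. For fixed $\mu-\nu$ the blocks have orthogonal domains and orthogonal ranges. So the resulting operator has norm on $\fh$ at most
\begin{equation}\label{band}
\|S\|_{L^2}\sum_{i\ge k}e^{-\beta i}.
\end{equation}

From now on $s$ ranges over a fixed disc $\Omega$, and all estimates are uniform in $s$.

\subsection{The core}

\begin{lemma}\label{core}
On $\fh$ we have $\bL_{\rm core}=\bB_{\rm core}+\bC_{\rm core}$, with both terms holomorphic in $s$. The operator $\bB_{\rm core}$ is triangular, and its norm tends to zero as $\beta\to\infty$. The operator $\bC_{\rm core}$ is of trace class.
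\end{lemma}

\begin{proof}
Let $\bB_{\rm core}$ consist of the blocks with $\mu>\nu$. Its norm is bounded by \eqref{band}.

An entry of $\bL_{\rm core}$ is an integral over a compact set of segments, with phase $\Phi=\xi\cdot p-\eta\cdot p'$. Here $p$ and $p'$ are the initial and final points of the segment. Let $\varrho^2=|\xi|^2+|\eta|^2\ge1$. Suppose that $|d\Phi|\le\delta\varrho$ somewhere on the support, with $\delta$ small. Then $(\xi,\eta)$ is within $O(\delta\varrho)$ of a pair to which \eqref{hyp} applies. So $Q_{a'}(\eta)-Q_a(\xi)\ge\frac34c_1\varrho^2$, and therefore $F(\eta)-F(\xi)\ge\frac12c_1\varrho^2$. The mean value theorem gives
\[
\mathcal G(\eta)-\mathcal G(\xi)\ge\frac{c_1\varrho^2}{2(1+C_1\varrho^2)}\ge\varepsilon,
\]
and so $\mu>\nu$. Hence for $\mu\le\nu$ we have $|d\Phi|\ge\delta\varrho$ on the support. Integration by parts shows that these entries are $O(\Lambda^{-\infty})$.
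\end{proof}

\subsection{The cusps}

Let $A_0$ be as in Theorem \ref{cusp}, and fix $A>A_0+2d_N$. Let $T_\gamma(s)$ be the finite rank operator in part (2) of that theorem, and put $\bT_\gamma=IT_\gamma I^*$. The choice of $A$ and $A'$ is made before that of $\beta$.

By \eqref{hyp2} and \eqref{level},
\begin{equation}\label{cone}
|p_\infty^*\xi|\ge c|\xi|\ \text{ if }\nu\ge0,\qquad |p_\infty'^*\eta|\ge c|\eta|\ \text{ if }\mu<0.
\end{equation}
So the Fourier coefficients of $l_i$ decay rapidly in the region $\nu\ge0$, and those of $l'_i$ decay rapidly in the region $\mu<0$. Elsewhere they grow polynomially. For large $\beta$, it follows that $l_i$ defines a bounded functional on $\fh$ and $l'_i$ defines a vector in $\fh$. Thus
\begin{equation}\label{T}
\bT(s)=\sum_ic_i(s)\,l'_i\otimes l_i,
\end{equation}
summed also over the cusps, is a meromorphic family of operators of finite rank on $\fh$. For large $\Re s$ it equals $\sum_\gamma\bT_\gamma$, and this series converges absolutely in trace norm.

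\begin{lemma}\label{tail}
Let $R$ be large, independently of $\Omega$ and $\beta$. For all large $\beta$ we have $\bL_\gamma=\bT_\gamma+\bB_\gamma+\bC_\gamma$ on $\fh$, with all terms holomorphic in $s$. The operators $\bB_\gamma$ are triangular, and $\sum_\gamma\|\bB_\gamma\|\to0$ as $\beta\to\infty$. Moreover $\sum_\gamma\|\bC_\gamma\|_{\rm tr}$ converges uniformly on $\Omega$.
\end{lemma}

\begin{proof}
Put $r_0=\min(r/8,\ \varepsilon^{-1}\log|\gamma|)$, and divide the blocks into three regions:
\[
\text{I}:\ \mu-\nu\ge r/8,\qquad \text{II}:\ r_0\le\mu-\nu<r/8,\qquad \text{III}:\ \mu-\nu<r_0.
\]
In region II we have $\mu-\nu\ge\varepsilon^{-1}\log|\gamma|$. Let $\bB_\gamma$ consist of the blocks of $\bL_\gamma$ in this region. By \eqref{band} and Theorem \ref{cusp}(1),
\[
\|\bB_\gamma\|\le C|\gamma|^{A_0-\beta/\varepsilon},
\]
with $C$ independent of $\beta\ge1$. With \eqref{count} this proves the claim on $\bB_\gamma$.

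The remainder $\bC_\gamma$ agrees with $\bL_\gamma-\bT_\gamma$ in regions I and III, and with $-\bT_\gamma$ in region II. We use three estimates.

\emph{(a) Every entry of $\bL_\gamma-\bT_\gamma$ is $O(|\gamma|^{-A}\Lambda^{2A'})$.} This is Theorem \ref{cusp}(2).

\emph{(b) In regions \textup{II} and \textup{III} the entries of $\bT_\gamma$ are $O(|\gamma|^{A_0}\Lambda^{-\infty})$.} One of $\mu,\nu$ equals $\pm r$. So $\mu-\nu<r/8$ implies $\nu\ge7r/8$ or $\mu\le-7r/8$. In the first case the coefficient of $l_i$ is $O(\Lambda^{-\infty})$, and in the second case that of $l'_i$ is.

\emph{(c) In region \textup{III} the entries of $\bL_\gamma$ are $O(|\gamma|^{A_0}\Lambda^{-\infty})$.} We may assume that $r$ is large. As in (b), either $\nu\ge r-r_0$ or $\mu\le-(r-r_0)$. By \eqref{level} and \eqref{cone},
\[
|p_\infty^*\xi|+|p_\infty'^*\eta|\ge c\Lambda e^{-\varepsilon r_0/2}=c\Lambda\max(\Lambda^{-1/8},|\gamma|^{-1/2}).
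\]
The form $p_\infty^*\xi$ involves only $dx$, and $p_\infty'^*\eta$ involves only $dx'$. The entry is the integral \eqref{kernel}, with phase $\Phi=\xi\cdot p_\gamma-\eta\cdot p'_\gamma$. By \eqref{limit},
\[
d\Phi=p_\infty^*\xi-p_\infty'^*\eta+O(\Lambda|\gamma|^{-1}).
\]
Hence $|d\Phi|\ge c\Lambda^{7/8}$ if $R$ is large. All derivatives of $\Phi$ are $O(\Lambda)$, uniformly in $\gamma$. So each integration by parts gains a factor $\Lambda^{-3/4}$, which proves (c).

We now sum the weighted entries of $\bC_\gamma$.

In region I the weight is at most $\Lambda^{-\beta/4\varepsilon}$. By (a), the sum is $O(|\gamma|^{-A})$ for large $\beta$.

In region II we have $r\ge\varepsilon^{-1}\log|\gamma|$, so $\Lambda\ge|\gamma|^{1/2}$. By (b), the sum is $O(|\gamma|^{-\infty})$.

In region III we take the geometric mean of (a) and of the bound given by (b) and (c). The entries are $O(|\gamma|^{(A_0-A)/2}\Lambda^{-\infty})$, so the sum is $O(|\gamma|^{(A_0-A)/2})$.

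All three bounds are summable over $\gamma$ by \eqref{count}.
\end{proof}

\subsection{The gluing formula}

Put $\bB=\bB_{\rm core}+\sum\bB_\gamma$ and $\bC=\bC_{\rm core}+\sum\bC_\gamma$. Choose $\beta$ so large that $\|\bB(s)\|\le\frac12$ on $\Omega$. Put $\bL=\bB+\bC+\bT$.

\begin{thm}\label{glue}
There is $s_0$, independent of $\Omega$, with the following property. For $s\in\Omega$ with $\Re s>s_0$, the spectral radius of $\bL(s)$ is less than one, and
\begin{equation}\label{formula}
\cD(s,V)=\det\nolimits_{\fh}\Big(1-(1-\bB(s))^{-1}\big(\bC(s)+\bT(s)\big)\Big).
\end{equation}
\end{thm}

\begin{proof}
Take $s_0$ so large that Lemma \ref{conv} applies and the series of Theorem \ref{cusp}(3) converge absolutely. The function
\[
\Delta(z)=\det\big(1-z(1-z\bB)^{-1}(\bC+\bT)\big)=\det\big((1-z\bB)^{-1}(1-z\bL)\big)
\]
is holomorphic for $|z|<2$. Its logarithmic derivative near $z=0$ is
\[
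\tr\big(\bB(1-z\bB)^{-1}-\bL(1-z\bL)^{-1}\big).
\]
Hence, for small $z$,
\begin{equation}\label{series}
\Delta(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}n\tr(\bL^n-\bB^n)\Big).
\end{equation}

Let $i$ index the terms of \eqref{L}. By Lemmas \ref{core} and \ref{tail},
\[
\bL^n-\bB^n=\sum_{i_1,\dots,i_n}\big(\bL_{i_n}\cdots\bL_{i_1}-\bB_{i_n}\cdots\bB_{i_1}\big),
\]
with convergence in trace norm. A product of triangular operators has zero diagonal. So the trace of a summand is the absolutely convergent sum of the diagonal entries of $\bL_{i_n}\cdots\bL_{i_1}$.

Each factor preserves smooth functions, whose Fourier series converge in $\fh$. So the product is $IL_{i_n}\cdots L_{i_1}I^*$. Its diagonal entries in chart $a$ have the form
\[
(2\pi)^{-2d}\int e^{i\xi\cdot(p-p')}\,d\mathfrak m,
\]
where $\mathfrak m$ is a smooth compactly supported density on the manifold of chains of $n$ segments. By \eqref{hyp}, the map $p-p'$ is a local diffeomorphism near its zeros. The image of $\mathfrak m$ under this map has summable Fourier coefficients, and their sum is its density at the origin. Using $\sum\psi_a^2=1$, we obtain
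\begin{equation}\label{chains}
\tr(\bL^n-\bB^n)=\sum\ \omega_1\cdots\omega_n\,\frac{e^{-s\ell_c}\tr\cT_c}{|\det(1-P_c)|}.
\end{equation}
The sum runs over the closed chains of $n$ segments. The $\omega_k$ are their weights \eqref{omega}, and $c$ is the closed geodesic traced out by the chain.

Fix $c$, and suppose that its primitive orbit crosses $\supp\chi$ exactly $k$ times. Then $c$ has $m_ck$ crossings, counted along its whole length. A chain which traces out $c$ consists of a starting point among the first $k$ crossings and a set $S$ of crossings containing that point. Its weight is the probability $\Pr(S)$ that $S$ is the set of stops, and $n=|S|$. By symmetry under the deck transformations of $c$,
\[
\sum_{\rm chains}\frac{\omega_1\cdots\omega_n}n=\frac1{m_c}\sum_{S\ne\varnothing}\ \sum_{z'\in S}\frac{\Pr(S)}{|S|}=\frac1{m_c}\big(1-\Pr(\varnothing)\big).
\]
The geodesic $c$ meets $\cK$, so it meets $\{\chi=1\}$, and $\Pr(\varnothing)=0$.

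All weights are non-negative. By Lemma \ref{conv}, the series in \eqref{series} therefore converges absolutely for $|z|\le1$, and at $z=1$ it is the series in \eqref{det}. So \eqref{series} holds for $|z|\le1$, which proves \eqref{formula}. It also shows that $\Delta(z)\ne0$ for $|z|\le1$. Hence $1-z\bL$ is invertible there.
\end{proof}

\section{Zeta functions and Poincar\'e series on manifolds with cusps}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be any disc which meets $\{\Re s>s_0\}$. The operators $\bB$ and $\bC$ are holomorphic on $\Omega$. The operator $\bT$ has finite rank and at most simple poles, which lie in the progressions $\lambda+\frac\kappa2\Z$. So the right side of \eqref{formula} is meromorphic on $\Omega$, with poles only at those points. The order of a pole is at most the number of terms in \eqref{T}. By Theorem \ref{cusp}(2), this number depends only on $\Omega$ and on the data in the cusps. The continuations to different discs agree by the identity theorem, and such discs exhaust $\C$.
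\end{proof}

\begin{proof}[Proof of Corollary \ref{zeta}]
Let $W$ be the quotient of $T(SM)$ by the flow direction, and let $\mathfrak o$ be the orientation line bundle of $M$. Over a cusp, $W$ is the homogeneous bundle associated with $\fn\oplus\bar\fn$. So the bundles $\bigwedge^jW\otimes E\otimes\mathfrak o$ are standard. The unstable bundle along $c$ is isomorphic to the normal bundle of $c$. Hence
\[
\sum_j(-1)^j\tr{\textstyle\bigwedge^j}P_c=\det(1-P_c)=(-1)^d\,\mathfrak o(c)\,|\det(1-P_c)|.
\]
It follows that
\[
\zeta(s)^{(-1)^d}=\prod_{j=0}^{2d}\cD\big(s,{\textstyle\bigwedge^j}W\otimes E\otimes\mathfrak o\big)^{(-1)^j}.
\]

If $M$ is a quotient of $\HH$, the stable bundle $W_s$ is smooth and homogeneous. The logarithm of $Z(s)$ is
\[
-\sum_c\frac{e^{-s\ell_c}\tr\rho(c)\tr\sigma(c)}{m_c\det(1-P_c^s)}.
\]
Moreover $|\det(1-P_c)|=e^{\kappa d_N\ell_c}\det(1-P_c^s)^2$. Let $V_\sigma$ be the homogeneous bundle of $\sigma$. Then
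\[
Z(s)=\prod_{j=0}^d\cD\big(s-\kappa d_N,{\textstyle\bigwedge^j}W_s\otimes E\otimes V_\sigma\big)^{(-1)^j}.
\]
Both statements now follow from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
Take $V=\bigwedge^dW^*\otimes E\otimes\mathfrak o$. Its sections over $\Sigma$ are twisted $d$-forms, and $\cT_t$ acts by push-forward. Fix $e\in E_q$ and $e'\in E_{q'}^*$.

The orbit pieces from $S_qM$ to $\Sigma$ form a $d$-dimensional manifold, immersed in $\Sigma$ by the final point. Let $u_s$ be its current of integration, with weight $e^{-st}\omega$ and with the parallel transport of $e$ as coefficient. In the same way, the orbit pieces from $z\in\Sigma$ to $S_{q'}M$ define a current $v_s$. Its weight is
\[
e^{-st}\tilde\chi(z)\prod_{0<t'<t}\big(1-\chi(\varphi_{t'}z)\big),
\]
and its coefficient is the parallel transport of $e'$. By (S1) and (S2), both weights are smooth and compactly supported. The spheres are oriented by the orientations of $T_qM$ and $T_{q'}M$, so both currents naturally take values in $\mathfrak o$.

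The two immersed manifolds are Lagrangian. So their conormal vectors correspond to Jacobi fields which vanish at $q$, respectively at $q'$. At such a zero $Q=0$. The argument for \eqref{hyp} shows that $Q$ is positive definite on the conormal bundle of $u_s$, and negative definite on that of $v_s$. As with the cusp functionals, for small charts and large $\beta$, the family $Iu_s$ is then holomorphic in $\fh$, and $v_sI^*$ is holomorphic in the dual of $\fh$.

The image of $u_s$ under finitely many terms of \eqref{L} is a current of the same kind. It agrees with the image computed in $\fh$, as one sees by mollifying $Iu_s$. This current is transverse to $v_s$, since $Q$ has opposite signs on the two conormal bundles. Mollifying again shows that their pairing in $\fh$ is their intersection pairing.

The intersection points correspond to arcs $c$ from $q$ to $q'$ with a chosen set of stops. Up to a sign which depends only on $d$, the sign of an intersection is that of the determinant of the map $J'(0)\mapsto J(\ell_c)$ on Jacobi fields with $J(0)=0$, computed in a parallel frame. This determinant is positive, because there are no conjugate points. So, for large $\Re s$,
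\[
\pm\langle\bL(s)^nIu_s,\,v_sI^*\rangle=\sum_c\Pr(c\text{ has exactly }n+1\text{ stops})\;e^{-s\ell_c}\langle\rho(c)e,e'\rangle.
\]
By (S2), only finitely many arcs have no stop with positive probability. We sum over $n$, using the bound on the spectral radius in Theorem \ref{glue}. Up to an entire function,
\[
\langle\mathcal P(s)e,e'\rangle=\pm\big\langle(1-\bL(s))^{-1}Iu_s,\,v_sI^*\big\rangle.
\]
Now $1-\bL=(1-\bB)\big(1-(1-\bB)^{-1}(\bC+\bT)\big)$. The second factor differs from the identity by a meromorphic family of trace class operators with polar parts of finite rank, and it is invertible at some point of $\Omega$. By the meromorphic Fredholm theorem its inverse is meromorphic on $\Omega$. This continues $\mathcal P$.

Finally let $M$ be a quotient of $\HH$. The Green function of $\HH$ at distance $\ell>0$ is a hypergeometric function of the form
\[
\sum_{k\ge0}g_k(s)\,e^{-(s+2k)\ell},
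\]
a convergent power series in $e^{-2\ell}$ which is meromorphic in $s$, see \cite{MW}. The resolvent kernel of $M$ is the sum of this function over the arcs from $q$ to $q'$. The first $k$ terms contribute $\sum_{i<k}g_i(s)\mathcal P(s+2i)$, with trivial $E$. The sum of the remainders converges for $\Re s>s_0-2k$, away from the poles of the Green function, and is meromorphic there. Since $k$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
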